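\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear,round]{natbib}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\def\E{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\Sp{\mathbb{S}}
\def\G{\mathcal{G}}
\def\D{\mathcal{D}}
\def\T{\mathsf{T}}
\def\kk{\mathsf{k}}
\def\bb{\mathsf{b}}
\def\one{\mathbf{1}}
\def\OP{O_{\mathbb{P}}}
\def\tm{t_{\mathrm{mix}}}
\def\ts{t^{\mathrm{sym}}_{\mathrm{mix}}}
\def\ds{d^{\mathrm{sym}}}
\def\Vt{V^{\mathrm{tr}}}
\def\Ve{V^{\mathrm{eq}}}
\def\eps{\varepsilon}

\begin{document}

\title{Mixing times of the spherical Sherrington--Kirkpatrick and Berlin--Kac models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
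The spherical Sherrington--Kirkpatrick and Berlin--Kac models are standard solvable examples of slow dynamics. Their classical solutions send the number $N$ of spins to infinity first, and so do not say when a finite system reaches equilibrium. Existing mixing bounds need high temperature or a well separated top eigenvalue, which excludes both models at and below the critical temperature.

We determine the mixing time of Langevin dynamics on the sphere for an \emph{arbitrary} quadratic Hamiltonian, modulo a reflection in the ordered phase, and give a necessary and sufficient spectral condition for cutoff. For the spherical spin glass, the critical mixing time has order exactly $N^{2/3}$. Below the critical temperature there is cutoff from symmetric initial laws at an explicit random time of order $N^{2/3}\log N$, and the logarithm of the worst-case mixing time is an explicit random multiple of $N^{1/3}$. For the critical Berlin--Kac model on a torus of side $L$, the mixing time has order $L^2$, $L^2\sqrt{\log L}$ and $L^{d/2}$ in dimensions $d=3$, $d=4$ and $d\ge5$. From the gamma duality of Sant, Jenkins and Ruggiero we deduce that power iteration with Gaussian noise preserves the Gibbs measure exactly. This also gives a rapidly mixing sampler for high-dimensional Bingham distributions.
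\end{abstract}

\section{Introduction}

Spherical models replace the hypercube of Ising configurations by a sphere and keep a quadratic Hamiltonian. A lattice Laplacian as coupling matrix gives the ferromagnet of \citet{BK}. A Gaussian random matrix gives the spherical Sherrington--Kirkpatrick (SSK) spin glass of \citet{KTJ}. In statistics the same Gibbs measures are known as \citet{Bingham} distributions.

In the limit of infinitely many spins, the Langevin dynamics of these models reduces to a Volterra equation. This underlies the theory of ageing \citep{CD,BDG} and of critical coarsening \citep{GL}. Equilibration, however, happens on time scales that diverge with $N$, and there the picture has rested on predictions. For the SSK model, \citet{RM} predicted barriers of order $N^{1/3}$, and \citet{FPS} and \citet{Barbier} found a crossover at times of order $N^{2/3}$ in the zero-temperature dynamics.

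The closest rigorous work is that of \citet{GGY}, who treat a Wigner matrix with a large spike. They prove mixing in time of order $\log N$ at high temperature, and at low temperature from symmetric initial laws, and they find the exponential rate of the worst-case mixing time. Their argument needs a gap of order one below the top eigenvalue, whereas the gap is of order $N^{-2/3}$ in the SSK model and $L^{-2}$ on a torus. The results of \citet{GJ} concern $p$-spin models with $p\ge3$. For Ising spins, a complete picture is available in the Curie--Weiss model \citep{LLP,DLP}, and a recent preprint gives the critical mixing time $N^{2/3+o(1)}$ in the Sherrington--Kirkpatrick model \citep{OpenAI}.

Here we solve the spherical problem with no assumption on the spectrum (Theorem~\ref{thm:main}). One explicit number $\rho>1$ separates three regimes: disordered ($\rho\to\infty$), ordered ($\rho\to1$) and critical (anything in between). In the first two we locate the cutoff and bound its window. In the third we find the mixing time up to constants and show that there is no cutoff. Theorems~\ref{thm:SK} and~\ref{thm:BK} give the consequences for the SSK and Berlin--Kac models.

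For Proposition~\ref{prop:exact} we use the \emph{gamma duality} of \citet{SJR}, devised for the Wright--Fisher diffusion with selection. They tilt the polynomial duality functions by an exponential which cancels the stationary weight, leaving standard Dirichlet components. Squared spins follow a Wright--Fisher diffusion, and we show that passing to the dual variable and back is one step of noisy power iteration. We thus obtain a discretisation of Langevin dynamics that has no bias and is linear up to normalisation. All our estimates are proved for this chain, uniformly in its step size.

Section~\ref{sec:model} sets up the model and explains why existing methods do not apply. Section~\ref{sec:duality} derives the chain from gamma duality and proves its basic properties. Section~\ref{sec:mixing} contains the main theorem and its applications, and Section~\ref{sec:discussion} lists what remains open.

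\section{The model and current limitations}\label{sec:model}

\subsection{Spherical dynamics with a quadratic Hamiltonian}

Let $N\ge3$, let $\Sp=\{x\in\mathbb{R}^N:|x|^2=N\}$, and let $A$ be a symmetric matrix. The Gibbs measure and the generator of Langevin dynamics are
\begin{equation}\label{eq:model}
\Pi(dx)\propto e^{\langle x,Ax\rangle/2}\,dx,\qquad
\mathcal{A}=\tfrac12\big(\Delta_{\Sp}+\langle Ax,\nabla_{\Sp}\rangle\big).
\end{equation}
Adding a multiple of the identity to $A$ changes neither. After a rotation we may therefore take
\[
A=-\mathrm{diag}(g_1,\dots,g_N),\qquad 0=g_1\le g_2\le\dots\le g_N,\qquad g:=g_2 .
\]
Write $x=(x_1,x_\perp)$ and $\bar x=(-x_1,x_\perp)$. The words \emph{even}, \emph{odd} and \emph{symmetric} refer to the map $x\mapsto\bar x$.

For a step size $0<h\le 1/(2\max\{1,g_N\})$, put $B=(I+hA)^{1/2}=\mathrm{diag}(b_i)$. Let $K$ be the kernel of
\begin{equation}\label{eq:chain}
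x\longmapsto\sqrt N\,\frac{Bx+\sqrt h\,\xi}{|Bx+\sqrt h\,\xi|},\qquad \xi\sim\mathcal{N}(0,I).
\end{equation}
We set $P_t=K^{\lfloor t/h\rfloor}$ for $h>0$, and $P_t=e^{t\mathcal{A}}$ for $h=0$. Let $d(t)=\sup_\mu\|\mu P_t-\Pi\|_{\mathrm{TV}}$. Following \citet{GGY}, let $\ds(t)$ be the same supremum over symmetric laws $\mu$, which include the uniform law. The first times at which these distances are at most $\eps$ are $\tm(\eps)$ and $\ts(\eps)$. \emph{Cutoff} means that the ratio of the times for $\eps$ and $1-\eps$ tends to one, for every $\eps$.

Define $\gamma>0$, and then $v$ and $\rho$, by
\begin{equation}\label{eq:rho}
v_i=\frac1{\gamma+g_i},\qquad \sum_{i=1}^Nv_i=N,\qquad v=v_1=\frac1\gamma,\qquad \rho=\frac1{v^2}\sum_{i=1}^Nv_i^2 .
\end{equation}
Note that $1\le v\le N$ and $N\le\rho v^2\le Nv$. When $g>0$, define also $\kappa<g$, $Q$ and $n$ by
\begin{equation}\label{eq:kappa}
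\sum_{i\ge2}\frac1{g_i-\kappa}=N,\qquad Q=N-\sum_{i\ge2}\frac1{g_i},\qquad n=\kappa Q .
\end{equation}
None of these depends on $h$. The step size enters only through $r(x)=|\log(1+hx)|/h$, read as $|x|$ when $h=0$. The letters $c,C$ denote positive constants which may change between occurrences.

\subsection{Existing mixing bounds and their limitations}

The Bakry--\'Emery criterion applies to \eqref{eq:model} essentially when $g_N<1$. For the SSK model this means $\beta<1/4$, far from the critical value $\beta=1$. The cutoff criterion of \citet{Salez} also needs non-negative curvature. At low temperature, \citet{GGY} use curvature on a cap around the top eigenvector and a drift bound to reach that cap. Both steps fail when $g\to0$, since the saddle points then have almost the same energy per spin as the ground state.

On the algorithmic side, \citet{GLLR} give a polynomial-time rejection sampler for $\Pi$. They point out that Markov chain methods were not known to mix rapidly for it.

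\section{Gamma duality on the sphere}\label{sec:duality}

\subsection{An exact discretisation}

Let $\alpha=(\frac12,\dots,\frac12)$, $\sigma_i=Nb_i^2/(2h)$ and $z_i=x_i^2/N$. Since $\langle\sigma,z\rangle=N/(2h)+\langle x,Ax\rangle/2$, the law of $z$ under $\Pi$ is the Wright--Fisher stationary law on the simplex,
\[
\Pi_\alpha^\sigma(dz)=c_{\alpha,\sigma}^{-1}\,e^{\langle\sigma,z\rangle}z^{\alpha-\one}dz ,
\]
where $c_{\alpha,\sigma}$ is the normalising constant and $\one$ is the vector of ones. The duality function of \citet{SJR} and the stationary law of their dual process are
\[
\mathsf{h}(z,l)=\frac{c_{\alpha,\sigma}}{c_{\alpha+l,0}}\,e^{-\langle\sigma,z\rangle}z^l,\qquad
\pi(l)=\frac{c_{\alpha+l,0}}{c_{\alpha,\sigma}}\,\frac{\sigma^l}{l!},\qquad l\in\mathbb{Z}_+^N .
\]

\begin{proposition}\label{prop:exact}
For every admissible $h>0$ we have $\Pi K=\Pi$.
\end{proposition}

\begin{proof}
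The tilt in $\mathsf h$ cancels the Gibbs weight, so
\[
\mathsf{h}(z,l)\,\Pi_\alpha^\sigma(dz)=\mathrm{Dir}(\alpha+l)(dz),\qquad
\mathsf{h}(z,l)\,\pi(l)=\prod_ie^{-\sigma_iz_i}\frac{(\sigma_iz_i)^{l_i}}{l_i!}.
\]
These are the two conditional laws of the probability measure $\mathsf{h}(z,l)\pi(l)\Pi_\alpha^\sigma(dz)$, whose $z$-marginal is $\Pi_\alpha^\sigma$. Hence $\Pi_\alpha^\sigma$ is preserved if we draw independent $l_i\sim\mathrm{Poisson}(\sigma_iz_i)$ and then $z'\sim\mathrm{Dir}(\alpha+l)$.

The variable $(b_ix_i+\sqrt h\xi_i)^2/h$ is non-central chi-squared with one degree of freedom and parameter $2\sigma_iz_i$. Half of it is therefore $\mathrm{Gamma}(\frac12+l_i)$ with $l_i\sim\mathrm{Poisson}(\sigma_iz_i)$. Normalising these independent variables gives $\mathrm{Dir}(\alpha+l)$, so $K$ acts on $z$ by the step just described. Thus the squared coordinates have the same law under $\Pi K$ and $\Pi$. Both measures are invariant under all coordinate sign changes, so they coincide.
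\end{proof}

That $\Pi$ is a mixture of Dirichlet laws was observed by \citet{KW}, and \eqref{eq:chain} is an instance of the noisy power method of \citet{HP}. We have not found the link between the two in the literature.

From now on we drop the normalisation in \eqref{eq:chain} and work with
\begin{equation}\label{eq:lift}
Y_{k+1}=BY_k+\sqrt{hR_k}\,\xi_k,\qquad R_k=|Y_k|^2/N,\qquad Y_0=y\ne0,
\end{equation}
where the $\xi_k$ are independent standard Gaussian vectors. Multiplying $y$ by a positive number multiplies the whole path by that number, and $\sqrt NY_k/|Y_k|$ has kernel $K$. We identify functions on $\Sp$ with $0$-homogeneous functions on $\mathbb{R}^N\setminus\{0\}$. Removing the normalisation is a finite-$N$ version of the integrating factor used by \citet{CD}.

Since $B=I+hA/2+O(h^2)$, as $h\to0$ the scheme \eqref{eq:lift} converges to the solution of the Lipschitz equation $dY=\frac12AY\,dt+N^{-1/2}|Y|\,dW$. This solution never vanishes, because $\log|Y|$ has bounded coefficients. Its generator on $0$-homogeneous functions is $\mathcal{A}$. Hence, for fixed $N$ and $A$,
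\begin{equation}\label{eq:limit}
K^k(x,\cdot)\longrightarrow e^{t\mathcal{A}}(x,\cdot)\quad\text{weakly, as }h\to0\text{ and }kh\to t.
\end{equation}

\subsection{Quadratic moments}

The vector $(\E Y_{k,i}^2)_i$ evolves by the positive semidefinite matrix $\mathsf{M}=B^2+\frac hN\one\one^\top$. Put $\lambda=1+h\gamma$ and
\[
\ell(y,y')=\sum_iv_iy_iy_i',\qquad \ell(y)=\ell(y,y),\qquad \delta(y,y')=|y||y'|-\langle y,y'\rangle .
\]
The first coordinate $Y_{k,1}$ is a martingale, with variance
\[
w_k(y)=\E Y_{k,1}^2-y_1^2=\sum_{j<k}h\,\E R_j .
\]
This is a diagonal quadratic form in $y$ with non-negative coefficients.

\begin{lemma}\label{lem:mom}
\begin{enumerate}
\item[(i)] If $Y$ and $Y'$ use the same noise, then $\E\ell(Y_1,Y_1')=\lambda\ell(y,y')+h\delta(y,y')$. In particular $M_k=\lambda^{-k}\ell(Y_k)/\ell(y)$ is a martingale, and $\E Y_{k,1}^2\le\lambda^k\ell(y)/v$.
\item[(ii)] $w_k(y)\le2\lambda^k\ell(y)/(\rho v)$.
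\item[(iii)] The probability that $M$ leaves $[\frac12,2]$ by step $k$ is at most $32\min\{vw_k(y)/\ell(y),\,(1+kh/v)/\rho\}$.
\item[(iv)] $\E\ell(Y_k)^2\le9e^6\ell(y)^2$ for $kh\le v$.
\item[(v)] $\E Y_{2m,i}^2-b_i^{4m}y_i^2\ge(mh/v)^2\,v_i\ell(y)/(\rho v^2)$. In particular $w_{2m}(y)\ge(mh/v)^2\ell(y)/(\rho v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from $v_ib_i^2=\lambda v_i-h$ and $\sum v_i=N$. For $q(y)=\sum v_i^2y_i^2\le v\ell(y)$, the same identity gives
\[
\E q(Y_{j+1})=\lambda\E q(Y_j)-h\lambda^j\ell(y)+h\rho v^2\,\E R_j .
\]
Summing over $j<k$ gives (ii). Summing with weights $\lambda^{-j-1}$ gives
\begin{equation}\label{eq:disc}
\rho v^2\sum_{j<k}h\lambda^{-j-1}\E R_j\le(v+kh)\ell(y).
\end{equation}

For any form $\tilde\ell(y)=\sum c_iy_i^2$ with $c_i\ge0$,
\begin{equation}\label{eq:var}
\mathrm{Var}\,\tilde\ell(Y_1)=\sum_ic_i^2\big(4hR_0b_i^2y_i^2+2h^2R_0^2\big)\le4hR_0\,(\max_ic_i)\,\E\tilde\ell(Y_1).
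\end{equation}
Until $M$ exits, the conditional variance of $M_{j+1}$ is therefore at most $8h\lambda^{-j-1}R_jv/\ell(y)$. Chebyshev's inequality for the stopped martingale and \eqref{eq:disc} give (iii).

For (iv), take $c_i=1/(3\gamma+g_i)\in[v_i/3,v_i]$. Then $N-\sum c_i\ge v-c_1=2c_1$, so
\[
\E\tilde\ell(Y_1)+2hR_0c_1\le(1+3h\gamma)\tilde\ell(y).
\]
By \eqref{eq:var}, $\E\tilde\ell(Y_1)^2$ is at most the square of the left side. Iterating gives (iv).

For (v), note that $(v_i)_i$ is an eigenvector of $\mathsf M$ with eigenvalue $\lambda$. Hence $\langle\one,\mathsf{M}^j\one\rangle\ge\lambda^jN^2/(\rho v^2)$. Expand $\mathsf{M}^{2m}$ according to the first and last occurrence of the rank-one term. All terms are non-negative, so
\[
(\mathsf{M}^{2m}-B^{4m})_{ij}\ge\frac{h^2}{N^2}\sum_{k,l<m}b_i^{2k}b_j^{2l}\langle\one,\mathsf{M}^{2m-2-k-l}\one\rangle\ge(\lambda^m-1)^2\frac{v_iv_j}{\rho v^2}.
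\]
Here we used $h\sum_{k<m}(b_i^2/\lambda)^k\ge\lambda v_i(1-\lambda^{-m})$. Finally, $\lambda^m-1\ge mh/v$.
\end{proof}

\subsection{Smoothing and coupling}

The next estimate replaces a curvature bound. Its form is that of the local gradient estimate of \citet{SZ}, with $w_k$ in the role of the cutoff function. Let $\psi(u)=u\log(e/u)$.

\begin{proposition}\label{prop:grad}
Let $f:\Sp\to(0,1]$ be smooth and $f_k=K^kf$. If $kh\le v$, then $w_k|\nabla f_k|^2\le36\,\psi(f_k)^2$ on $\mathbb{R}^N\setminus\{0\}$.
\end{proposition}

\begin{proof}
We use induction on $k$, starting from $w_0=0$. Write $w_k(x)=\sum c_ix_i^2$. Lemma~\ref{lem:mom}(i) gives $c_i\le e$. Fix $y$ and put $s=h|y|^2/N$. For $0\le t<s$ define
\[
U_t(x)=\E f_k(x+\sqrt{s-t}\,\xi),\qquad W_t(x)=w_k(x)+(s-t)\Big(1+\sum_ic_i\Big).
\]
Then $U_0(By)=f_{k+1}(y)$ and $W_0(By)=w_{k+1}(y)$. With $\D=\partial_t+\frac12\Delta$ we have $\D U=0$, $\D W=-1$ and $|\nabla W|^2\le4eW$.

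Let $p=\nabla U$, $F=|p|^2/\psi$ and $\Theta=\nabla^2U-(\psi'/\psi)pp^\top$, with $\psi,\psi'$ evaluated at $U$. Since $\psi''(u)=-1/u$, differentiation gives
\[
\D F=\frac{|\Theta|^2}{\psi}+\frac{|p|^4}{2U\psi^2},\qquad
\nabla F=\frac{2\Theta p}{\psi}+\frac{\psi'}{\psi^2}|p|^2p,\qquad
\D\psi(U)=-\frac{|p|^2}{2U}.
\]
Now use $0\le\psi'\le\psi/U$ and $\psi\ge U$, and complete two squares:
\begin{align*}
\D(WF)&\ge\frac{W|\Theta|^2-2|\nabla W||\Theta||p|}{\psi}+\frac{W|p|^4}{2U\psi^2}-\frac{|\nabla W||p|^3}{U\psi}-\frac{|p|^2}{\psi}\\
&\ge-\Big(1+\frac{3|\nabla W|^2}{2W}\Big)\frac{|p|^2}U\ge-18\,\frac{|p|^2}U .
\end{align*}
Thus $\Xi=WF-36\psi(U)$ satisfies $\D\Xi\ge0$.

The function $\Xi$ is bounded. Indeed $U\ge\min f$ and $|p|\le C(s-t)^{-1/2}$. Also $|p|\le C/|x|$, because $|\nabla f_k(x)|\le C/|x|$ and $1/|x|$ is superharmonic for $N\ge3$. So $\Xi$ is a submartingale along a Brownian motion started at $By$. Its limit at time $s$ is non-positive by the induction hypothesis, and hence $\Xi_0(By)\le0$.

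Finally, $\nabla f_{k+1}(y)$ is orthogonal to $y$, and $s$ has zero derivative in directions orthogonal to $y$. Therefore $|\nabla f_{k+1}(y)|\le|B\nabla U_0(By)|\le|\nabla U_0(By)|$, which completes the induction.
\end{proof}

Write $\tau_m(y,y')=\|K^m(y,\cdot)-K^m(y',\cdot)\|_{\mathrm{TV}}$.

\begin{lemma}\label{lem:couple}
Let $m\ge1$. In (i) and (ii), assume $mh\le v$.
\begin{enumerate}
\item[(i)] If $y$ and $y'$ are joined by a path of length at most $C$ on which $w_m\ge c$, then $\tau_m(y,y')\le1-c'$, where $c'>0$ depends only on $c$ and $C$.
\item[(ii)] $\tau_m(y,y')^2\le288\,\delta(y,y')/\sqrt{w_m(y)w_m(y')}$.
\item[(iii)] If $Y$ and $Y'$ use the same noise, then $\E\delta(Y_m,Y_m')\le\ell(y-y')/\min\{mh,v\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Proposition~\ref{prop:grad} says that $|\nabla\log\log(e/f_m)|\le6/\sqrt{w_m}$. In case (i), $f_m(y)\ge\frac12$ therefore forces $f_m(y')\ge c'$, which proves the claim.

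Replacing $(y,y')$ by $(ay,y'/a)$ with $a>0$ changes neither $\delta$ nor the two sides of (ii). So we may assume $|y|=|y'|$, in which case $|y-y'|^2=2\delta$. Assume also $w_m(y)\ge w_m(y')$. It suffices to show that $\tau_m\le12|y-y'|/\sqrt{w_m(y)}$. This is trivial unless $|y-y'|\le\sqrt{w_m(y)}/4$. In that case $w_m\ge w_m(y)/4$ on the segment from $y$ to $y'$, since $\sqrt{w_m}$ is $\sqrt e$-Lipschitz. Proposition~\ref{prop:grad} and $\psi\le1$ then give (ii).

The same rescaling shows that $\delta(Y_k,Y_k')$ never increases. Indeed, when $|y|=|y'|$ the noise cancels, and
\[
2\delta(Y_1,Y_1')\le|Y_1-Y_1'|^2=|B(y-y')|^2\le2\delta(y,y').
\]
By Lemma~\ref{lem:mom}(i) and $2\ell(x,x')\le\ell(x)+\ell(x')$, it follows that
\[
v(1-\lambda^{-m})\,\E\delta(Y_m,Y_m')\le\lambda^{-m}\E\ell(Y_m,Y_m')-\ell(y,y')\le\tfrac12\ell(y-y').
\]
Since $\lambda^m\ge1+mh/v$, we obtain (iii).
\end{proof}

\section{A sharp mixing-time formula}\label{sec:mixing}

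\subsection{Three regimes}

\begin{theorem}\label{thm:main}
Consider any sequence of matrices $A$ with $N\to\infty$, and any admissible step sizes $h\ge0$. Fix $\eps\in(0,1)$.
\begin{enumerate}
\item[(a)] If $\rho\to\infty$, then both $\tm(\eps)$ and $\ts(\eps)$ equal $(\log\rho)/r(\gamma)+O(v)$.
\item[(b)] If $\rho$ stays in a compact subset of $(1,\infty)$, then for large $N$
\[
\tfrac12e^{-t/v}\le d(t)\le Ce^{-ct/v}\quad(t\ge0),\qquad \ds(cv)\ge c,
\]
and neither $d$ nor $\ds$ has cutoff.
\item[(c)] If $\rho\to1$, then $\kappa>0$ eventually, $n\to\infty$, and
\[
\ts(\eps)=t_*+O(1/\kappa),\qquad t_*:=\max\Big\{\frac2{r(-g)},\,\frac3{2r(-\kappa)}\Big\}\log n .
\]
\end{enumerate}
The constants depend only on $\eps$ in (a) and (c), and only on the compact set in (b). In particular, $\ds$ has cutoff if and only if $\min\{\rho-1,1/\rho\}\to0$.
\end{theorem}

It is enough to treat $h>0$, with estimates uniform in $h$. Upper bounds then pass to $h=0$ by \eqref{eq:limit} and the lower semicontinuity of total variation. Each lower bound comes from a closed set, not depending on $h$, to which the chain gives more mass than $\Pi$ does. These pass to $h=0$ by the Portmanteau theorem. The last assertion follows from (a)--(c) by taking subsequences. Part (c) is proved in Section~\ref{sec:ordered}. For (a) and (b) we normalise starting points by $\ell(y)=v$.

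\begin{proof}[Proof of (a)]
Let $L$ be a large constant and $k=\lceil(\log\rho+L)/\log\lambda\rceil$. By Lemma~\ref{lem:mom}(iii), $M$ stays in $[\frac12,2]$ up to step $k$ with probability $1-o(1)$. Run two copies with the same noise. Lemma~\ref{lem:couple}(iii) gives $\E\delta(Y_k,Y_k')\le4$. With $m=\lfloor v/(2h)\rfloor$ we have $mh\ge v/4$. By Lemma~\ref{lem:mom}(v), both $w_{2m}(Y_k)$ and $w_{2m}(Y_k')$ are then at least $e^L/32$ with probability $1-o(1)$. Lemma~\ref{lem:couple}(ii) and Proposition~\ref{prop:exact} give
\[
d\big((k+2m)h\big)\le Ce^{-L/2}+o(1).
\]

For the lower bound, let $\phi(y)=\rho vy_1^2/\ell(y)$. At $k=\lceil\log\rho/\log\lambda\rceil$, from any start, Lemma~\ref{lem:mom}(ii) gives $\E Y_{k,1}^2\le4$. Also $\ell(Y_k)\ge\rho v/2$ with probability $1-o(1)$. By stationarity, $\Pi(\phi\ge L)\le8/L+o(1)$.

Now start from $\pm e_1$ with a random sign, and take the largest $k$ with $\lambda^k\le\rho/(8L)$. Then $\mathrm{Var}\,Y_{k,1}\le1/(4L)$ given the sign. With probability at least $1-1/L-o(1)$ we have $|Y_{k,1}|\ge\frac12$ and $\ell(Y_k)\le\rho v/(4L)$, so $\phi(Y_k)\ge L$. Hence $\ds(kh)\ge1-9/L-o(1)$.
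\end{proof}

\begin{proof}[Proof of (b)]
Here $v\to\infty$, since $\rho v^2\ge N$.

\emph{Even functions.} We claim that for every $\eta\in(0,1]$ there is $c_\eta>0$ such that, for large $N$,
\begin{equation}\label{eq:even}
\mathrm{osc}(P_{2\eta v}f)\le(1-c_\eta)\,\mathrm{osc}(f)\qquad\text{for all bounded even }f.
\end{equation}
By Lemma~\ref{lem:mom}(i),(iv) and the Paley--Zygmund and Markov inequalities, there are universal constants with
\[
\PP\big(v/2\le\ell(Y_k)\le C_0v\big)\ge c_0,\qquad kh\le v.
\]
Choose an integer $J$ with $128e/J\le c_0^2/4$, and let $m=\lfloor\eta v/(Jh)\rfloor$. We have $\sum_{j<J}\E w_m(Y_{jm})=w_{Jm}(y)\le e$. So for any two starting points there is $j<J$ with
\[
\E w_m(Y_{jm})+\E w_m(Y_{jm}')\le2e/J .
\]

Run the copies independently for $jm$ steps. With probability at least $c_0^2$, both values of $\ell$ lie in $[v/2,C_0v]$. Then run them with the same noise for $m$ steps. By Lemma~\ref{lem:mom}(iii), the probability that the first event occurs and either value of $\ell$ then falls below $v/4$ is at most $128e/J$. Together with Lemma~\ref{lem:couple}(iii), this shows that with probability at least $c_0^2/2$ the final states $x,x'$ satisfy
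\[
\ell(x)\ell(x')\ge v^2/16,\qquad \delta(x,x')\le C_\eta .
\]

Rescale to $|x|=|x'|$ as in Lemma~\ref{lem:couple}, so that $|x-x'|\le C_\eta$. As $\sqrt{\ell/v}$ is $1$-Lipschitz, both $\ell(x)$ and $\ell(x')$ are at least $c_\eta v$. For even test functions we may replace $x_1,x_1'$ by their absolute values. The polygonal path $x\to x+e_1\to x'+e_1\to x'$ then has bounded length, and $\ell\ge c_\eta v$ along it. With $m'=\lfloor\eta v/(2h)\rfloor$, Lemma~\ref{lem:mom}(v) gives $w_{2m'}\ge c_\eta$ on this path. Lemma~\ref{lem:couple}(i) now proves \eqref{eq:even}.

\emph{Odd functions.} Let $\ell_\perp(y)=\ell(y)-vy_1^2$ and $m=\lfloor v/(2h)\rfloor$. Lemma~\ref{lem:mom}(v) gives $\E\ell_\perp(Y_{2m})\ge(\rho-1)v/(16\rho)$. Using Lemma~\ref{lem:mom}(iv) as before,
\begin{equation}\label{eq:perp}
\PP\big(\ell_\perp(Y_{2m})\ge cv,\ \ell(Y_{2m})\le Cv\big)\ge c .
\end{equation}
On this event the segment from $Y_{2m}$ to $\bar Y_{2m}$ has bounded length, and $w_{2m}\ge c$ along it. Since $\bar Y$ is a copy of the chain started from $\bar y$, Lemma~\ref{lem:couple}(i) gives $\tau_{4m}(y,\bar y)\le1-c$. So $K^{4m}$ contracts the supremum norm of odd functions by the factor $1-c$. Splitting a function into its even and odd parts and iterating gives $d(t)\le Ce^{-ct/v}$.

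\emph{Lower bounds.} Start from $e_1$. Let $\nu_k$ be the law of $Y_k$ minus the law of $\bar Y_k$, restricted to $\{y_1>0\}$. From any point of this half-space, the one-step Gaussian density at a point of the half-space exceeds that at its reflection. Hence $\nu_k\ge0$ by induction. Moreover $\int y_1\,d\nu_k=1$ and $\int y_1^2\,d\nu_k\le\lambda^k$. By Cauchy--Schwarz, $\nu_k$ has mass at least $\lambda^{-k}$. Thus $\PP(Y_{k,1}\ge0)\ge\frac12+\frac12e^{-kh/v}$. This gives the lower bound on $d$, which rules out cutoff for $d$.

By \eqref{eq:perp} and stationarity, $\Pi(\ell_\perp>c_1\ell)\ge c_1$ for some $c_1>0$. Starting from $\pm e_1$, for $kh\le\eta v$, Lemma~\ref{lem:mom}(i) gives $\E\ell_\perp(Y_k)\le2\eta v$ and $w_k(e_1)\le2\eta$. The closed set $\{\ell_\perp\le c_1\ell\}$ then has probability at least $1-C\eta$. Hence $\ds(cv)\ge c$. On the other hand, \eqref{eq:even} gives $\ds(2\eta v)\le1-c_\eta$ for arbitrarily small $\eta$. This rules out cutoff for $\ds$.
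\end{proof}

\subsection{The ordered regime}\label{sec:ordered}

Assume $\rho\to1$, that is, $\sum_{i\ge2}v_i^2=o(v^2)$. For fixed $L\ge0$,
\[
\sum_{i\ge2}\frac1{g_i-L/v}=\sum_{i\ge2}\frac{v_i}{1-(L+1)v_i/v}=N-v+o(v).
\]
Hence $Q\sim v$, $\kappa v\to\infty$ and $n\to\infty$. Also $Q\le v$.

The following vectors and matrices are indexed by $i\ge2$:
\[
H=\mathrm{diag}(g_i)-\tfrac1N\one\one^\top,\quad \T=I-hH,\quad u_i=\frac1{g_i-\kappa},\quad V_i^*=\frac1{g_iQ},\quad \|x\|_*^2=\kappa\sum_{i\ge2}\frac{x_i^2}{g_i}.
\]
Put $\bb=1-hg$, $\kk=1-h\kappa$ and $\theta=1-0.9h\kappa$. The matrix $\T$ is positive semidefinite with non-negative entries, and $\T u=\kk u$. So its spectrum lies in $[0,\kk]$. From $Q=\kappa\sum u_i/g_i$ and direct computation,
\begin{equation}\label{eq:Vstar}
NV^*=H^{-1}\one=\sum_{l\ge0}h\T^l\one,\qquad 1+\langle\one,V^*\rangle=\frac NQ,\qquad |V^*|^2\le\frac1n .
\end{equation}
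We also use that, for $0<x\le x'\le1/(2h)$,
\begin{equation}\label{eq:rates}
x\le r(-x)\le\frac x{x'}\,r(-x'),\qquad\text{and}\qquad r(-x)\ge0.8\,r(-x')\ \text{ if }x\ge0.9x'.
\end{equation}

In this subsection the starting point and the number of steps satisfy
\begin{equation}\label{eq:range}
y_1^2+\frac1Q\sum_{i\ge2}\frac{y_i^2}{g_i}=1,\qquad 0.9t_*\le mh\le2t_* .
\end{equation}
Then $\theta^m\le1/n$ by \eqref{eq:rates}, and $mh=o(Q)$. Since $\ell(y)\le v$, we have $\E Y_{k,1}^2\le e$ for $k\le m$. All $\OP$ bounds below are uniform over \eqref{eq:range}.

We compare $Y$ with a process that is Gaussian given $\G=\sigma(\xi_{k,1}:k\ge0)$. Using the same noise, define
\[
Z_0=y,\qquad Z_{k+1}=BZ_k+\sqrt{h\bar R_k}\,\xi_k,\qquad \bar R_k=\E[\,|Z_k|^2\mid\G\,]/N .
\]
By induction, $\bar R_k$ depends only on $\xi_{j,1}$ with $j<k$. The second moments of $Z$ evolve by $\mathsf M$, so $\E\bar R_k=\E R_k$ and $\E Z_{k,1}^2\le e$. Given $\G$, the vector $Z_{k,\perp}$ has independent Gaussian coordinates, with means $\mu_{k,i}=b_i^ky_i$ and variances $V_{k,i}=\sum_{j<k}hb_i^{2(k-1-j)}\bar R_j\le V_{k,2}$. Put $s_k=|\mu_k|^2/N$ and $p_k=s_k+Z_{k,1}^2/N$. Then
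\begin{equation}\label{eq:V}
\bar R_k=p_k+\frac{\langle\one,V_k\rangle}N,\qquad V_k=\sum_{j<k}hp_j\,\T^{k-1-j}\one=\Vt_k+\Ve_k .
\end{equation}
Here the deterministic transient $\Vt$ collects the terms $s_j$, and $\Ve$ collects the terms $Z_{j,1}^2/N$.

\begin{lemma}\label{lem:gauss}
Under \eqref{eq:range}, with $D=Y-Z$,
\begin{enumerate}
\item[(i)] $\E D_{m,1}^2+\E\|D_{m,\perp}\|_*^2+\E V_{m,2}\le C/n$;
\item[(ii)] $|\Ve_m-Z_{m,1}^2V^*|=\OP(1/n)$;
\item[(iii)] $Z_{m,1}$ and $1/Z_{m,1}$ are $\OP(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u_i'=1/(g_i-0.9\kappa)\le10/g_i$ and $\mathcal N(x)=\sum_{i\ge2}u_i'x_i^2$. We have $u_i'b_i^2=\theta u_i'-h$, and convexity gives $\sum u_i'\le0.9N+0.1(N-Q)=N-Q/10$. Therefore
\[
\E\mathcal N(Y_{k+1})\le\theta\,\E\mathcal N(Y_k)+h\E Y_{k,1}^2-\tfrac1{10}hQ\,\E R_k .
\]
Iterating, with $\mathcal N(y)\le10Q$, gives
\begin{equation}\label{eq:R}
\sum_{k<m}h\theta^{m-1-k}\,\E R_k\le C/n .
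\end{equation}
This bounds $\E V_{m,2}$.

Next we estimate $\eta_k=\big||Z_k|-(N\bar R_k)^{1/2}\big|$. We have
\begin{equation}\label{eq:eta}
\E[\eta_k^2\mid\G]\le\frac{\mathrm{Var}(|Z_k|^2\mid\G)}{N\bar R_k}\le\frac{2|V_k|^2}{N\bar R_k}+\frac{4s_kV_{k,2}}{\bar R_k}.
\end{equation}
Since $|\T^l\one|^2\le\kk^l\langle\one,\T^l\one\rangle$, the triangle and Cauchy--Schwarz inequalities in \eqref{eq:V} give
\[
|V_k|^2\le\langle\one,V_k\rangle\sum_{j<k}hp_j\kk^{k-1-j}.
\]
For the second term of \eqref{eq:eta}, let $a_l=\frac hN\langle\one,\T^l\one\rangle$ and $\Gamma_k=1+\sum_{l<k}a_l$. As $s_k$ is non-increasing, $\bar R_k\ge s_k\Gamma_k$. The sequence $\kk^{-j}a_j$ is also non-increasing. Cut it into blocks of length $l_0=\lceil1/(\kappa h)\rceil$ and bound each block by the first. This gives
\[
(\T^l\one)_2=\bb^l+\sum_{j<l}\bb^{l-1-j}a_j\le C(1+\kappa hl)\,\kk^l\,\Gamma_l .
\]
Inserting these bounds in \eqref{eq:eta},
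\[
\E\eta_k^2\le C\sum_{j<k}h\,\E p_j\,\big(1+\kappa h(k-j)\big)\kk^{k-j}.
\]
By \eqref{eq:range}, $\sum_{j<m}h\E p_j\le CQ/N$ and $\sum_{j<m}h\theta^{m-j}\E p_j\le CQ/(Nn)$. Also $\sum_lh(1+\kappa hl)(\kk/\theta)^l\le C/\kappa$. Hence
\begin{equation}\label{eq:etasum}
\frac NQ\sum_{k<m}h\,\E\eta_k^2\le\frac C\kappa,\qquad \frac NQ\sum_{k<m}h\theta^{m-k}\E\eta_k^2\le\frac C{\kappa n}.
\end{equation}

Let $\epsilon_k=\E(R_k^{1/2}-\bar R_k^{1/2})^2$ and $\mathcal E=\sum_{k<m}h\epsilon_k$. Then $\E D_{k,1}^2\le\mathcal E$ for $k\le m$. From $\sqrt N|R_k^{1/2}-\bar R_k^{1/2}|\le|D_k|+\eta_k$ and Young's inequality,
\[
(N-Q/20)\,\epsilon_k\le\E|D_k|^2+(20N/Q)\,\E\eta_k^2 .
\]
Consequently
\begin{align*}
\E\mathcal N(D_{k+1})&\le\theta\,\E\mathcal N(D_k)-h\E|D_{k,\perp}|^2+h(N-Q/10)\epsilon_k\\
&\le\theta\,\E\mathcal N(D_k)-\tfrac1{20}hQ\epsilon_k+h\mathcal E+(20N/Q)\,h\E\eta_k^2 .
\end{align*}
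Summing over $k<m$ gives $(Q/20-mh)\mathcal E\le C/\kappa$, so $\mathcal E\le C/n$. Iterating the same inequality and using \eqref{eq:etasum} then gives $\E\mathcal N(D_m)\le C/(\kappa n)$. Since $\|x_\perp\|_*^2\le\kappa\mathcal N(x)$, this proves (i).

For (ii), the identity $V^*=\T V^*+\frac hN\one$ yields
\[
Z_{m,1}^2V^*-\Ve_m=y_1^2\T^mV^*+\sum_{k<m}\Big(2Z_{k,1}\sqrt{h\bar R_k}\,\xi_{k,1}+h\bar R_k\xi_{k,1}^2\Big)\T^{m-1-k}V^* .
\]
Here $|\T^lV^*|\le\theta^ln^{-1/2}$. By \eqref{eq:R}, the first term and the terms in $\xi_{k,1}^2$ have total expected norm at most $Cn^{-3/2}$. Multiply the remaining martingale terms by the indicators of $|Z_{k,1}|\le L$. Their sum then has mean square at most $CL^2/n^2$, again by \eqref{eq:R}. By Doob's inequality, all the indicators equal one with probability at least $1-C/L^2$.

For (iii), let $R^{\mathrm{tr}}_k=s_k+\langle\one,\Vt_k\rangle/N\le\bar R_k$. By \eqref{eq:Vstar}, $\E(\bar R_k-R^{\mathrm{tr}}_k)\le e/Q$. So $Z_{m,1}$ differs from the Gaussian variable $y_1+\sum_{k<m}(hR^{\mathrm{tr}}_k)^{1/2}\xi_{k,1}$ by at most $emh/Q=o(1)$ in mean square. That variable has mean $y_1$ and variance at least $\sum_{k<m}hs_k\Gamma_{m-1-k}$. The spectral theorem and \eqref{eq:Vstar} give
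\begin{equation}\label{eq:Gamma}
\Gamma_l=1+\langle\one,(I-\T^l)V^*\rangle\ge(1-\kk^l)N/Q .
\end{equation}
Keeping the terms with $k<m/2$, the variance is at least $(1-o(1))(1-y_1^2)$. Thus the mean or the variance is bounded away from zero, and (iii) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(c)]
\emph{The transient.} Take $m=\lceil t_*/h\rceil+2l_0$, so that $\bb^{m-2l_0}\le n^{-2}$ and $\kk^m\le n^{-3/2}$. Then $\|\mu_m\|_*^2\le n\bb^m\le1/n$. We claim that $|\Vt_m|\le C/n$.

For $j\ge m-l_0$, monotonicity gives $s_j\le\kappa\sum_{i\ge m-2l_0}hs_i\le1/(Nn)$. By \eqref{eq:Vstar}, these terms contribute at most $n^{-3/2}$ to $|\Vt_m|$. For $l\ge l_0$, the function $x(1-hx)^l$ decreases on $[\kappa,1/h]$, so
\[
|\T^l\one|=N|\T^lHV^*|\le N\kappa\,\kk^ln^{-1/2}.
\]
The terms with $j<m-l_0$ therefore contribute at most $2n^{1/2}\kk^m\Lambda$, where
\[
\Lambda=\max_{i\ge2}\,g_i\sum_{j<m}h(b_i^2/\kk)^j\le\max_{i\ge2}\,\min\{g_iu_i,\,g_imh\}.
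\]
If $\kappa\le0.9g$, then $\Lambda\le10$. Otherwise $\Lambda\le2+2\kappa mh\le C\log n$, while $\kk^m\le n^{-1.6}$ by \eqref{eq:rates}. This proves the claim.

\emph{Upper bound.} Write $Z_{m,\perp}=\mu_m+\sqrt{V_m}\,\zeta$ coordinatewise, where $\zeta$ is standard Gaussian and independent of $\G$. Using $(\sqrt a-\sqrt b)^2\le(a-b)^2/b$ and Lemma~\ref{lem:gauss},
\[
\E\Big[\big\|\big(\sqrt{V_m}-|Z_{m,1}|\sqrt{V^*}\big)\zeta\big\|_*^2\,\Big|\,\G\Big]\le\frac{n\,|V_m-Z_{m,1}^2V^*|^2}{Z_{m,1}^2}=\OP(1/n).
\]
Also $a_*:=\E\|\sqrt{V^*}\zeta\|_*^2=n|V^*|^2\le1$. Writing $\hat x=x_\perp/|x_1|$, we conclude that from every starting point
\begin{equation}\label{eq:approx}
\big\|\hat Y_m-\sqrt{V^*}\zeta\big\|_*=\OP(n^{-1/2}).
\end{equation}

Couple two copies so that they share $\zeta$. For even test functions we may restart them from $x=(1,\hat Y_m)$ and $x'=(1,\hat Y_m')$. For large $L$, with probability close to one,
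\[
\|x_\perp\|_*\le L,\qquad \|x_\perp'\|_*\le L,\qquad \|x_\perp-x_\perp'\|_*\le Ln^{-1/2}.
\]
From such states, run the copies with the same noise for $k=\lceil L'/(\kappa h)\rceil$ steps, with $L'\ge2$ a constant. Since $\ell(x-x')\le L^2/(\kappa n)$, Lemma~\ref{lem:couple}(iii) bounds the mean of the final $\delta$ by $L^2/(nL')$. The first coordinates remain $1+o(1)$ in probability, because their variances are at most $\lambda^k(1+L^2/(\kappa v))-1=o(1)$.

For the chain started from $e_1$ we have $\E Y_{j,1}^2\ge1$, and hence $N\E R_j\ge\Gamma_j$. By \eqref{eq:Gamma}, $w_k(e_1)\ge(L'-1)/n$. Since $w_k(z)\ge z_1^2w_k(e_1)$, Lemma~\ref{lem:couple}(ii) gives $\tau_{2k}(x,x')\le CL/L'+o(1)$. Choosing $L$ and then $L'$ large proves the upper bound.

\emph{Lower bound.} By Proposition~\ref{prop:exact}, \eqref{eq:approx} also holds with $Y_m$ replaced by a sample from $\Pi$. Start the chain from the symmetric point $y=\sqrt{gQ}\,e_2$, and let $m=\lfloor(t_*-L/\kappa)/h\rfloor$. Below, $N\to\infty$ first and then $L\to\infty$.

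Suppose first that $t_*=2\log n/r(-g)$. Then $\kappa\ge3g/4$ by \eqref{eq:rates}. Under $\Pi$, \eqref{eq:approx} therefore gives $x_2/x_1=\OP(n^{-1/2})$. For the chain, $Y_{m,2}$ has squared mean $gQ\bb^m\ge e^L/n$ and variance at most $C/n$ by \eqref{eq:R}, while $Y_{m,1}=\OP(1)$. So the closed set $\{nx_2^2\ge e^{L/2}x_1^2\}$ has probability tending to one for the chain and to zero under $\Pi$.

Otherwise $\kk^m\ge e^Ln^{-3/2}$, and $\kappa\le0.9g$ by \eqref{eq:rates}. Then $nV_i^*=\kappa/g_i\ge\kappa u_i/10$, so
\[
n\langle V^*,\Vt_m\rangle\ge\frac{\kappa N}{10}\sum_{j<m}hs_j\kk^{m-1-j}\ge\frac n{10}\,\kk^m(1-\bb^m)\ge\frac{e^L}{20\sqrt n}.
\]
With Lemma~\ref{lem:gauss}(ii), this gives
\[
\E\big[\|Z_{m,\perp}\|_*^2\mid\G\big]\ge n\langle V^*,V_m\rangle\ge a_*Z_{m,1}^2+\big(e^L/20-\OP(1)\big)n^{-1/2}.
\]
By the Gaussian Poincar\'e inequality, the conditional variance of $\|Z_{m,\perp}\|_*$ is at most $V_{m,2}=\OP(1/n)$. Lemma~\ref{lem:gauss}(i),(iii) now show that the closed set
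\[
\big\{\|x_\perp\|_*\ge(\sqrt{a_*}+e^{L/2}n^{-1/2})\,|x_1|\big\}
\]
has probability tending to one for the chain. Under $\Pi$ its probability tends to zero, by \eqref{eq:approx} and because $\|\sqrt{V^*}\zeta\|_*$ has mean at most $\sqrt{a_*}$ and variance at most $1/n$.

For the passage to $h=0$, let $h\to0$ along a subsequence on which the same case occurs.
\end{proof}

\subsection{Sampling from the Gibbs measure}

\begin{corollary}\label{cor:sample}
There are universal $C$ and $N_0$ such that $\ts(\eps)\le CN\log(2/\eps)$ for all $N\ge N_0$, all $A$, all admissible $h\ge0$ and all $\eps\in(0,1)$.
\end{corollary}

\begin{proof}
If the bound failed for $\eps=1/4$, there would be a sequence with $N\to\infty$ and $\ts(1/4)/N\to\infty$ along which $\rho$ converges in $[1,\infty]$. This contradicts Theorem~\ref{thm:main}, since $v\log\rho\le v\log(N/v)\le N$ and, in case (c), $t_*=o(Q)$. The oscillation of an even function is halved in time $\ts(1/4)$, so the general case follows by iteration.
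\end{proof}

Consider the Bingham density proportional to $e^{\langle z,Sz\rangle}$ on the unit sphere. Take $A=2S/N$, shifted as in Section~\ref{sec:model}, and the largest admissible $h$. From a uniform start, the iteration \eqref{eq:chain} is within $\eps$ of this law, up to the scaling by $\sqrt N$, after
\[
O\big((N+\lambda_{\max}(S)-\lambda_{\min}(S))\log(2/\eps)\big)
\]
steps. Once $B$ is computed, each step is one matrix--vector product, with no accept--reject correction. This supplies a rapidly mixing chain for the problem of \citet{GLLR}.

\subsection{The Sherrington--Kirkpatrick and Berlin--Kac models}

We now take $h=0$. Let $\Sigma=\sum_{i\ge2}g_i^{-2}$. Definitions \eqref{eq:rho} and \eqref{eq:kappa} give
\begin{equation}\label{eq:vQ}
v=Q+\sum_{i\ge2}\frac1{g_i(1+vg_i)},\qquad \rho-1=\sum_{i\ge2}\frac1{(1+vg_i)^2}.
\end{equation}

\begin{lemma}\label{lem:spec}
\begin{enumerate}
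\item[(i)] If $v_0>0$ and $Q+\frac12v_0\,\#\{i\ge2:g_i\le1/v_0\}\ge v_0$, then $v\ge v_0$.
\item[(ii)] If $|Q|\le C\sqrt\Sigma$ and $vg\ge c$, then $v\asymp\sqrt\Sigma$ and $\rho-1\asymp1$.
\item[(iii)] If $Q>0$, then $\rho-1\le\Sigma/Q^2$ and $1-\kappa/g\le g\Sigma/Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $v<v_0$, each term of the first sum in \eqref{eq:vQ} with $g_i\le1/v_0$ is at least $v_0/2$. This gives (i). In (ii), the two sums have orders $\Sigma/v$ and $\Sigma/v^2$, and the claim follows. For (iii), use $v\ge Q$ and $Q=\kappa\sum u_i/g_i\le g^2\Sigma/(g-\kappa)$.
\end{proof}

For the SSK model, $A=\beta W$, where $W$ is a GOE matrix with off-diagonal variance $1/N$ and eigenvalues $\omega_1>\dots>\omega_N$. Besides the semicircle law and $\omega_1,-\omega_N\to2$, we use two known facts. First, the variables $N^{2/3}(\omega_1-\omega_k)$ converge in finite-dimensional distributions to points $0<\chi_2<\chi_3<\cdots$, with $\chi_k$ of order $k^{2/3}$ almost surely \citep{RRV,Virag}. Second \citep{LS,JKOP},
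\begin{equation}\label{eq:rmt}
\sum_{i\ge2}\frac1{\omega_1-\omega_i}=N+\OP(N^{2/3}),\qquad \sum_{i\ge2}\frac1{(\omega_1-\omega_i)^2}=\OP(N^{4/3}).
\end{equation}
In the next theorem and its proof, $\OP$ refers to the law of $W$.

\begin{theorem}\label{thm:SK}
Consider Langevin dynamics for the SSK model, and fix $\eps\in(0,\frac12)$.
\begin{enumerate}
\item[(i)] For fixed $\beta<1$ there is cutoff, and $\tm(\eps)/\log N\to(1-\beta)^{-2}$ in probability.
\item[(ii)] For $\beta=1+O(N^{-1/3})$, both $N^{-2/3}\tm(\eps)$ and its reciprocal are $\OP(1)$, and there is no cutoff.
\item[(iii)] For fixed $\beta>1$ there is cutoff from symmetric initial laws, and
\[
\ts(\eps)=\frac{2\log N+\OP(1)}{3\beta(\omega_1-\omega_2)},\qquad
\log\tm(\eps)=\frac{\beta-1}2\,N(\omega_1-\omega_2)+\OP(\log N).
\]
In particular, $\ts(\eps)/(N^{2/3}\log N)\to2/(3\beta\chi_2)$ and $N^{-1/3}\log\tm(\eps)\to(\beta-1)\chi_2/2$ in law.
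\end{enumerate}
\end{theorem}

\begin{proof}
For (i), the semicircle law gives $\beta\omega_1+\gamma\to1+\beta^2$. So $\gamma\to(1-\beta)^2$ and $\rho\asymp N$, and Theorem~\ref{thm:main}(a) applies.

By \eqref{eq:rmt}, $Q=N(1-1/\beta)+\OP(N^{2/3})$, and both $1/g$ and $\sqrt\Sigma$ have order $N^{2/3}$ in probability. For (ii), note that $\eta\,\#\{k:\chi_k\le1/(2\eta)\}\to\infty$ as $\eta\to0$. So Lemma~\ref{lem:spec}(i) applies with $v_0=\eta N^{2/3}$, with probability close to one for small $\eta$. Lemma~\ref{lem:spec}(ii) and Theorem~\ref{thm:main}(b) give the claim.

In (iii), Lemma~\ref{lem:spec}(iii) gives $\rho\to1$ and $\kappa/g=1-\OP(N^{-1/3})$. Hence $\log n=\frac13\log N+\OP(1)$, and Theorem~\ref{thm:main}(c) gives the statements on $\ts$.

For $\tm$ we follow the outline of \citet{GGY}, and compare it with the mass of a band $E=\{|x_1|\le c_0\}$, where $c_0\in(0,1]$ is fixed. Under $\Pi$, the density of $x_1$ at $s$ is proportional to the density of $\sum_{i\ge2}\zeta_i^2/g_i$ at $N-s^2$, with $\zeta_i$ independent standard Gaussians. Integrating out $\zeta_2$, it is proportional to
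\[
F(s)=\E_\zeta\big[(X-s^2)^{-1/2}e^{-g(X-s^2)/2};\,X>s^2\big],\qquad X=N-\sum_{i\ge3}\zeta_i^2/g_i .
\]
The variable $X$ has mean $Q+1/g$ and variance at most $2\Sigma=\OP(g^{-2})$. Since $g/g_3$ is bounded away from one in probability,
\[
\log\E_\zeta e^{-gX/2}=-\frac{gN}2-\frac12\sum_{i\ge3}\log\Big(1-\frac g{g_i}\Big)=-\frac{gQ}2+\OP(1).
\]
As $\int_{s^2<X}(X-s^2)^{-1/2}ds\le\pi$, we get $\int F\le\pi$ and $\int_{|s|\le c_0}F\le e^{-gQ/2+\OP(1)}$. For lower bounds, restrict $X$ to within two standard deviations of its mean. This gives $\int_{|s|\le c_0}F\ge N^{-1/2}e^{-gQ/2-\OP(1)}$. Integrating over $X-1<s^2<X$ gives $\int F\ge cN^{-1/2}$. Therefore
\[
-\log\Pi(E)=\tfrac12gQ+\OP(\log N)=\tfrac12(\beta-1)N(\omega_1-\omega_2)+\OP(\log N).
\]

The test function $\max\{-1,\min\{1,x_1/c_0\}\}$ shows that the spectral gap is at most $C\Pi(E)$. Since $d(t)\ge\frac12e^{-t\cdot\mathrm{gap}}$, we have $\tm(\eps)\ge c/\Pi(E)$.

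Conversely, $g_N\le5\beta$ with probability tending to one. Then $w_{\lfloor1/h\rfloor}\ge c$ on $\Sp$, uniformly in $h$, because $\E R_k\ge|B^kx|^2/N$. Since $\delta(x,\bar x)=2x_1^2$, Lemma~\ref{lem:couple}(ii) and \eqref{eq:limit} give $\|P_1(x,\cdot)-P_1(\bar x,\cdot)\|_{\mathrm{TV}}\le\frac12$ on $E$ if $c_0$ is small. The set $E$ is symmetric, so Corollary~\ref{cor:sample} gives $P_{N^2}(x,E)\ge\Pi(E)/2$ for every $x$. Hence $P_{N^2+1}$ contracts the supremum norm of odd functions by the factor $1-\Pi(E)/4$. Even functions are covered by Corollary~\ref{cor:sample}. Thus $\tm(\eps)\le CN^2/\Pi(E)$.
\end{proof}

For the Berlin--Kac model, $A$ is $\beta$ times the lattice Laplacian on $(\mathbb{Z}/L\mathbb{Z})^d$, with $d\ge3$ and $N=L^d$. Let $p_t$ be the heat kernel of the lattice Laplacian on $\mathbb{Z}^d$. The critical point is $\beta_c=\int_0^\infty p_t(0)\,dt$.

\begin{theorem}\label{thm:BK}
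Fix $\eps\in(0,\frac12)$ and let $L\to\infty$. At $\beta=\beta_c$ there is no cutoff, and
\[
\tm(\eps)\asymp
\begin{cases}L^2,&d=3,\\ L^2\sqrt{\log L},&d=4,\\ L^{d/2},&d\ge5.\end{cases}
\]
For fixed $\beta>\beta_c$ there is cutoff from symmetric initial laws, with $\ts(\eps)\sim\dfrac{(d-2)L^2\log L}{2\pi^2\beta}$.
\end{theorem}

\begin{proof}
The gaps are $2\beta\sum_j(1-\cos(2\pi k_j/L))\asymp|k|^2/L^2$, for $k\in\mathbb{Z}^d\cap(-L/2,L/2]^d$. So $g\sim4\pi^2\beta/L^2$, and $\Sigma$ has order $L^4$, $L^4\log L$ or $L^d$ in the three cases. If $p_t^L$ is the heat kernel on the torus, then
\[
\frac\beta N\sum_{i\ge2}\frac1{g_i}=\int_0^\infty\big(p_t^L(0)-L^{-d}\big)dt=\beta_c+O(L^{2-d}).
\]
Indeed, standard heat-kernel bounds give $0\le p_t^L(0)-p_t(0)\le CL^{-d}$ for $t\le L^2$. The integrals of $p_t(0)$ and of $p_t^L(0)-L^{-d}$ over $t\ge L^2$ are both $O(L^{2-d})$. Hence $Q=N(1-\beta_c/\beta)+O(L^2)$.

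At $\beta_c$, the number of gaps below $1/(\eta L^2)$ has order $\eta^{-d/2}$. So Lemma~\ref{lem:spec}(i) applies with $v_0=\eta L^2$ for small $\eta$. Lemma~\ref{lem:spec}(ii) and Theorem~\ref{thm:main}(b) give the first claim. For $\beta>\beta_c$, Lemma~\ref{lem:spec}(iii) gives $\rho\to1$ and $\kappa\sim g$. Then $n\asymp L^{d-2}$, and Theorem~\ref{thm:main}(c) gives the second.
\end{proof}

\section{Discussion}\label{sec:discussion}

Gamma duality attaches to every quadratic Hamiltonian on the sphere a chain with the exact Gibbs measure. Removing the normalisation gives closed equations for its second moments. The variance of the top coordinate then serves as the weight in a gradient estimate which holds whatever the curvature. Together these reduce the mixing time to the roots $\gamma$ and $\kappa$ of two explicit equations.

Some questions are left open. In the critical regime we find only the order of the mixing time. For the SSK model one expects $d(tN^{2/3})$ to converge in law to a functional of the points $\chi_k$. In the ordered regime, $t_*$ is attained by the worst symmetric initial law, so for the uniform law it is only an upper bound. Finally, the proof relies on the Hamiltonian being a homogeneous quadratic, and it covers neither an external field nor $p$-spin interactions with $p\ge3$.

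\end{document}
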